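\documentclass[11pt]{article}

\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Cout}{\mathcal{C}^{\mathrm{out}}}
\newcommand{\Cin}{\mathcal{C}^{\mathrm{in}}}
\newcommand{\Csc}{\mathcal{C}^{\mathrm{sc}}}
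\newcommand{\Cun}{\mathcal{C}^{\mathrm{un}}}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\Loop}{\mathsf{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Critical Exponents and Scaling Limit of\\ Bidirected Percolation above Six Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In bidirected percolation on $\Z^d$, the two orientations of every edge are open independently with probability $p$, and the classes of mutually reachable vertices are called strongly connected clusters. We determine their critical behavior for the nearest-neighbor model with $d\ge 11$ and for sufficiently spread-out models with $d>6$.

The rescaled critical clusters converge, as measures, to the Brownian loop soup of intensity one. The cluster of the origin contains $x$ with probability asymptotic to a multiple of $|x|^{4-2d}$, has at least $n$ vertices with probability asymptotic to a multiple of $n^{1-d/2}$, and reaches distance $r$ with probability of order $r^{2-d}$. Above $p_c$, the infinite strongly connected cluster has density of order $(p-p_c)^2$. The proofs use no small parameter, and apply whenever $d>6$ and the critical two-point function of undirected percolation has Gaussian asymptotics.
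\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $G$ be the graph on $\Z^d$ in which $x\sim y$ when $\|x-y\|_1=1$ (the \textbf{nearest-neighbor} model, for which we put $L=1$) or when $0<\|x-y\|_\infty\le L$ (the \textbf{spread-out} model). Every edge of $G$ carries two opposite \textbf{arcs}. Under $\Pb_p$, the arcs are open independently with probability $p$. We write $x\leadsto y$ when an open directed path, possibly of length zero, leads from $x$ to $y$, and $x\rightleftarrows y$ when $x\leadsto y\leadsto x$. The \textbf{outward}, \textbf{inward} and \textbf{strongly connected} clusters of $x$ are
\begin{equation}
\Cout_x=\{y:x\leadsto y\},\qquad \Cin_x=\{y:y\leadsto x\},\qquad \Csc_x=\Cout_x\cap\Cin_x .
\end{equation}
We also use $\Pb_p$ for undirected bond percolation on $G$, with connection relation $\leftrightarrow$, clusters $\Cun_x$ and critical point $p_c$. An exploration of $\Cout_x$ needs to inspect at most one arc of each edge, and this gives the following fact.

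\begin{lemma}[{\cite[Lemma~2.1]{Linusson}}]\label{lem:law}
The vertex sets $\Cout_x$, $\Cin_x$ and $\Cun_x$ have the same law. In particular, $\Pb_p(x\leadsto y)$ equals the undirected two-point function $\tau_p(x,y)=\Pb_p(x\leftrightarrow y)$.
\end{lemma}

Lemma~\ref{lem:law} says nothing about the joint law of $\Cout_x$ and $\Cin_x$, which is what governs $\Csc_x$. Liu, Rolla and Shi~\cite{LRS} proved that infinite strongly connected clusters appear exactly at $p_c$. They also showed that $\E_{p_c}|\Csc_0|$ is finite when an open triangle diagram is smaller than $1$, which holds for large $d$. Since $\E_{p_c}|\Cun_0|=\infty$, the two models then have different critical behavior, in agreement with simulations~\cite{NGZ,WangLi}. In this article we identify that behavior.

We write $\Pb=\Pb_{p_c}$, $\tau=\tau_{p_c}$ and $\tau(x)=\tau(0,x)$. Throughout the paper we assume that
\begin{equation}\label{eq:H}
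d>6\qquad\text{and}\qquad \tau(x)\sim A|x|^{2-d}\quad\text{as }|x|\to\infty,\text{ for some }A\in(0,\infty). \tag{H}
\end{equation}
This is a statement about undirected percolation only. It is a theorem for the nearest-neighbor model with $d\ge11$~\cite{Hara,FH}, and for the spread-out model with $d>6$ and $L$ large~\cite{HHS}. All our results are unconditional in these cases.

\subsection{Critical exponents}

Our first result describes the spatial extent of a critical strongly connected cluster. Let $\Lambda_r(x)=\{y\in\Z^d:\|y-x\|_\infty\le r\}$ and $\Lambda_r=\Lambda_r(0)$.

\begin{theorem}\label{thm:twopoint}
There is a constant $\kappa\in[1,\infty)$ such that
\begin{equation}\label{eq:twopoint}
\Pb(0\rightleftarrows x)\sim \kappa^2\tau(x)^2\sim(\kappa A)^2|x|^{4-2d}\qquad\text{as }|x|\to\infty .
\end{equation}
Moreover, for $r\ge1$,
\begin{equation}\label{eq:radius}
\Pb(\Csc_0\not\subseteq\Lambda_r)\asymp r^{2-d}.
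\end{equation}
\end{theorem}

Define
\begin{equation}\label{eq:D}
D=\frac{\Gamma(d/2-1)}{4\pi^{d/2}\kappa A},
\end{equation}
so that Brownian motion with generator $D\Delta$ has Green function $\mathsf G(x)=\kappa A|x|^{2-d}$. The same constant determines the tail of the volume.

\begin{theorem}\label{thm:volume}
As $n\to\infty$,
\begin{equation}
\Pb(|\Csc_0|\ge n)\sim\frac{2}{d-2}\,(4\pi D)^{-d/2}\,n^{1-d/2}.
\end{equation}
\end{theorem}

\begin{corollary}
For $a>0$, the moment $\E|\Csc_0|^a$ is finite if and only if $a<d/2-1$.
\end{corollary}

Question~1.12 of~\cite{LRS} asks whether the nearest-neighbor model has $\E|\Csc_0|<\infty$ exactly when $d>4$. The case $a=1$ of the corollary confirms this for every $d\ge11$. Dimensions $7$ to $10$ would follow from~\eqref{eq:H}. We prove nothing about $3\le d\le6$.

\begin{remark}
The undirected volume tail is of order $n^{-1/2}$ whenever~\eqref{eq:H} holds, whereas the exponent in Theorem~\ref{thm:volume} keeps changing with $d$. In the language of physics, the Fisher exponent is $1+d/2$. Wang and Li~\cite{WangLi} report the complete-graph value $4$ from simulations on seven-dimensional tori. Theorem~\ref{thm:volume} shows that $4$ is not the infinite-volume exponent of any model satisfying~\eqref{eq:H}.
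\end{remark}

Next, we consider the supercritical phase. Let $\theta(p)=\Pb_p(|\Cun_0|=\infty)$ and $\theta_{\mathrm{sc}}(p)=\Pb_p(|\Csc_0|=\infty)$.

\begin{theorem}\label{thm:density}
For $p\in(p_c,1]$, we have $\theta_{\mathrm{sc}}(p)\asymp(p-p_c)^2$.
\end{theorem}

Quadratic growth of the giant strong component is classical on the complete graph~\cite{Karp,LS}. Our proof does not give the constant, and~\eqref{eq:twopoint} suggests the following.

\begin{question}
Does $\theta_{\mathrm{sc}}(p)/\theta(p)^2$ converge to $\kappa$ as $p\downarrow p_c$?
\end{question}

\subsection{The scaling limit}

Let $\cM$ be the space of finite measures on $\R^d$ with the weak topology. To a strongly connected cluster $S$ and a scale $r$ we attach the measure
\begin{equation}
\mu^r_S=r^{-2}\sum_{x\in S}\delta_{x/r}.
\end{equation}
Let $\mathbb B_{x,t}$ be the law of the occupation measure of a Brownian bridge from $x$ to $x$ with duration $t$ and generator $D\Delta$. The \textbf{Brownian loop measure}~\cite{LW,LeJan}, viewed as a measure on $\cM$, is
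\begin{equation}\label{eq:loop}
\Loop=\int_{\R^d}dx\int_0^\infty\frac{dt}{t}\,(4\pi Dt)^{-d/2}\,\mathbb B_{x,t}.
\end{equation}
The \textbf{loop soup of intensity one} is the Poisson process $\Pi$ with intensity $\Loop$. A \textbf{test function} is a bounded continuous $F:\cM\to\R$ for which there are a compact set $K$ and $\delta>0$ such that $F(\mu)=0$ whenever $\mu(K)\le\delta$.

\begin{theorem}\label{thm:soup}
At $p=p_c$, for every test function $F$,
\begin{equation}
\sum_S F(\mu_S^r)\ \longrightarrow\ \sum_{\mu\in\Pi}F(\mu)\qquad\text{in distribution as }r\to\infty,
\end{equation}
where the first sum runs over all strongly connected clusters.
\end{theorem}

The lattice enters the limit only through $D$, which changes the speed of the loops and not their traces. The intensity is the same for all models satisfying~\eqref{eq:H}.

\begin{remark}
Large undirected clusters, and hence large outward clusters, have super-Brownian scaling limits in high dimensions by work of Blanc-Renaudie and Hutchcroft~\cite{BRH}; see also~\cite{CCHS2}. The closest precursor of Theorem~\ref{thm:soup} is the study of large cycles in undirected critical percolation by Carpenter and Werner~\cite{CW}, who predict a Brownian loop limit for those cycles. Theorem~\ref{thm:soup} concerns entire strongly connected clusters with their volume measures. We do not prove convergence in the Hausdorff metric.
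\end{remark}

\subsection{A reversed FKG inequality}

The FKG inequality gives $\Pb(v\leadsto x\leadsto u)\ge\tau(v,x)\tau(x,u)$. All the results above rest on a matching upper bound.

\begin{theorem}\label{thm:reverse}
There is $C<\infty$ such that $\Pb(v\leadsto x\leadsto u)\le C\tau(v,x)\tau(x,u)$ for all $v,x,u\in\Z^d$.
\end{theorem}

The two paths in this event may share arcs. The expansion of~\cite[Section~3]{LRS} accounts for the shared segments by a series of ladder diagrams, and a small triangle is needed to sum it. We use that expansion only where the rungs of the ladder are long. To handle the remaining parts, we prove by a local modification that $\E_q|\Csc_0|=o(\E_q|\Cun_0|)$ as $q\uparrow p_c$. This qualitative gain makes it possible to sprinkle from some $q<p_c$ all the way to $p_c$.

To pass from bounds to asymptotics, we show that distant points of a strongly connected cluster typically lie on a single cycle, up to overlaps near the points themselves. Once the arcs near those points are fixed, the FKG and BK inequalities bound the probability of such a cycle from below and from above by asymptotically equal quantities.

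\subsection{Notation and known results}

A \textbf{path} is directed and self-avoiding, and may have length zero. Paths are \textbf{disjoint} if they share no arc. A connection occurs \textbf{off} a vertex set if it is realized by a path avoiding that set. We put $\jb x=\max\{|x|,1\}$. Constants $c,C$ may change from line to line and depend on $G$.

Assumption~\eqref{eq:H} gives $\tau(x)\asymp\jb x^{2-d}$, and the usual convolution estimates give $\tau^{*2}(x)\le C\jb x^{4-d}$ and $\tau^{*3}(x)\le C\jb x^{6-d}$. In particular, the triangle condition holds and
\begin{equation}
T_K:=\sum_{(v,u)\notin\Lambda_K^2}\tau(v)\tau(v,u)\tau(u)\longrightarrow0\qquad\text{as }K\to\infty .
\end{equation}
Since one of $|a-w|$ and $|w-b|$ is at least $|a-b|/2$, we also have
\begin{equation}\label{eq:3G}
\tau(a,w)\tau(w,b)\le C\tau(a,b)\bigl[\tau(a,w)+\tau(w,b)\bigr].
\end{equation}
We use the following results on undirected percolation, all valid under~\eqref{eq:H}.
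\begin{enumerate}
\item[(P1)] For $q<p_c$, the volume $|\Cun_0|$ has an exponential tail, and $\chi_q:=\E_q|\Cun_0|\asymp(p_c-q)^{-1}$~\cite{AN}.
\item[(P2)] We have $\Pb(|\Cun_0|\ge n)\le Cn^{-1/2}$, and $\theta(p)\asymp p-p_c$ for $p>p_c$~\cite{BA}. In particular, critical clusters are finite and $\vartheta(n):=\Pb(0\leadsto\Lambda_n^c)\to0$.
\item[(P3)] Uniformly in $n$, we have $\sum_{x\in\Lambda_n,\,y\notin\Lambda_n,\,x\sim y}\Pb(0\leftrightarrow x\text{ in }\Lambda_n)\le C$; see~\cite[Theorem~1.5(a)]{HS} and~\cite{CH}.
\item[(P4)] There is a probability measure $\nu$, the incipient infinite cluster measure, with the following property~\cite[Theorem~1.1]{CCHS}. Let $V_n,W_n\subseteq\Lambda_n^c$ be such that $\Pb(0\leftrightarrow V_n\text{ off }W_n)>0$. Then $\Pb(E\mid0\leftrightarrow V_n\text{ off }W_n)\to\nu(E)$ for every cylinder event $E$.
\end{enumerate}

\subsection{Organization}

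Section~\ref{sec:reverse} establishes a weighted form of Theorem~\ref{thm:reverse}. Theorem~\ref{thm:density} is deduced in Section~\ref{sec:density}, Theorem~\ref{thm:twopoint} in Section~\ref{sec:twopoint}, and Theorems~\ref{thm:soup} and~\ref{thm:volume} in Section~\ref{sec:soup}. Appendix~\ref{app:ratio} derives from (P4) the limit of a conditioned two-point function.

\section{Proof of Theorem~\ref{thm:reverse}}
\label{sec:reverse}

\subsection{Ladders}

A \textbf{cell} from a pair of vertices $(v,u)$ to a pair $(v',u')$ consists of three paths, from $v$ to $u'$, from $u'$ to $v'$, and from $v'$ to $u$. The middle path is its \textbf{rung}. A \textbf{ladder} with pairs $(v_0,u_0),\dots,(v_n,u_n)$ consists of a cell from each pair to the next, such that all $3n$ paths are disjoint. We allow $n=0$. Part~(i) of the next lemma is an iterated form of~\cite[Lemma~3.1]{LRS}.

\begin{lemma}\label{lem:ladder}
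\begin{enumerate}
\item[$(i)$] The union of a path from $v$ to $x$ and a path from $x$ to $u$ contains a ladder from $(v,u)$ to $(x,x)$ with at least one cell.
\item[$(ii)$] Every vertex $w$ of a cell of a ladder starting from $(v,u)$ satisfies $v\leadsto w\leadsto u$ within the ladder.
\item[$(iii)$] An open ladder from $(x,x)$ to $(v,u)$ realizes $\{v\leadsto x\leadsto u\}$ and $\{u\leadsto v\}$ disjointly.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), call the paths $\gamma_1,\gamma_2$ and induct on their total length. If they are disjoint, they form one cell with a trivial rung. Otherwise, let $u_1$ be the tail of the first arc of $\gamma_1$ that belongs to $\gamma_2$, and let $v_1$ be the last vertex of $\gamma_1$ on $\gamma_2[u_1,u]$. The paths $\gamma_1[v,u_1]$, $\gamma_2[u_1,v_1]$ and $\gamma_2[v_1,u]$ are disjoint and form a cell. They are also disjoint from $\gamma_1[v_1,x]$ and $\gamma_2[x,u_1]$, to which the induction hypothesis applies.

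The first cell is a walk from $v_0$ through $u_1$ and $v_1$ to $u_0$, so (ii) follows by induction on the number of cells. For (iii), we may assume $n\ge1$. By (ii), the first $n-1$ cells give $x\leadsto v_{n-1}$ and $u_{n-1}\leadsto x$. The last cell without its rung extends these to $x\leadsto u$ and $v\leadsto x$, and its rung gives $u\leadsto v$.
\end{proof}

\subsection{A comparison of the two susceptibilities}

Let $\chi^{\mathrm{sc}}_q=\E_q|\Csc_0|$. The lower bound in the following proof uses the triangle diagram as in Aizenman and Newman~\cite{AN}.

\begin{lemma}\label{lem:little-o}
We have $\chi^{\mathrm{sc}}_q/\chi_q\to0$ as $q\uparrow p_c$.
\end{lemma}

\begin{proof}
Fix $y\ne0$ and a box $Q$ containing $0$ and $y$. Let $q\in[p_c/2,p_c)$ and
\[
E(x,z)=\{x\rightleftarrows0,\ y\leadsto z,\ y\not\leadsto0,\ 0\not\leadsto z\}.
\]
We will show that
\begin{equation}\label{eq:twosided}
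\chi^{\mathrm{sc}}_q\chi_q-2\chi_q^2\,\tau^{*3}(y)\le\sum_{x,z}\Pb_q(E(x,z))\le C_Q\,\chi_q ,
\end{equation}
with $C_Q$ independent of $q$. Dividing by $\chi_q^2$, letting $q\uparrow p_c$ and then $|y|\to\infty$ proves the lemma.

\emph{Lower bound.} Condition on $B=\Cin_0$ and on the arcs with head in $B$. This determines $\Csc_0$ and reveals nothing about the arcs inside $B^c$. The event $\{y\leadsto z,\ y\not\leadsto0\}$ equals $\{y\leadsto z\text{ off }B\}$. By the BK inequality, its conditional probability is at least $\tau_q(y,z)-\sum_{w\in B}\tau_q(y,w)\tau_q(w,z)$. Together with the tree-graph bound $\Pb_q(x,w\in B)\le\sum_a\tau_q(x,a)\tau_q(w,a)\tau_q(a,0)$, this gives
\[
\sum_{x,z}\Pb_q(x\rightleftarrows0,\ y\leadsto z,\ y\not\leadsto0)\ge\chi_q^{\mathrm{sc}}\chi_q-\chi_q^2\,\tau^{*3}(y).
\]
Suppose that the event on the left occurs together with $0\leadsto z$. An open path $\gamma$ from $0$ to $x$ lies in $B$, and an open path $\gamma'$ from $y$ to $z$ lies in $B^c$. An open path from $0$ to $z$ contains a segment from some $a\in\gamma$ to some $b\in\gamma'$ that is disjoint from both. By BK, this case contributes at most
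\[
\sum_{x,z,a,b}\tau_q(0,a)\tau_q(a,x)\tau_q(a,b)\tau_q(y,b)\tau_q(b,z)\le\chi_q^2\,\tau^{*3}(y).
\]

\emph{Upper bound.} When $x\leadsto z$, call an arc an \textbf{exit} for $(x,z)$ if it lies on every open path from $x$ to $z$, its tail is in $\Csc_x$, and its head is not. An open path that leaves $\Csc_x$ never returns, so there is at most one exit. Let $t(x,a,z)$ be the probability that there is an exit with tail $a$. By translation invariance, for every $a$,
\begin{equation}\label{eq:exit}
\sum_{x,z}t(x,a,z)=\sum_{a',z}t(0,a',z)\le\chi_q .
\end{equation}

The terms of~\eqref{eq:twosided} with $x\in Q$ or $z\in Q$ add up to at most $2|Q|\chi_q$. Let $x,z\notin Q$ and $\omega\in E(x,z)$. Let $e_1$ be the first arc entering $Q$ on an open path from $x$ to $0$. Let $e_2$ and $e_3$ be the last arcs leaving $Q$ on open paths from $0$ to $x$ and from $y$ to $z$, respectively. Define $\omega'$ by opening all arcs inside $Q$ and closing all arcs between $Q$ and $Q^c$ except $e_1,e_2,e_3$.

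In $\omega'$, the box $Q$ is strongly connected to $x$, and $x\leadsto z$. The only open arc leaving $Q\cup\Cout_0(\omega)$ is $e_3$, and this set contains $x$ but not $z$. Furthermore, no open arc of $\omega'$ leaves $\Z^d\setminus(Q\cup\Cin_0(\omega))$, because the tail of $e_1$ is in $\Cin_0(\omega)$. This last set contains the head of $e_3$ but not $x$. Thus $e_3$ is an exit for $(x,z)$ in $\omega'$. Only arcs touching $Q$ were changed, so $\Pb_q(E(x,z))\le C_Q\sum_{a\in Q}t(x,a,z)$. Now~\eqref{eq:exit} completes the proof.
\end{proof}

\subsection{A weighted bound on ladders}

Later we will attach ladders to one another, so we also need to control their size. Fix a box $Q=\Lambda_s(z_0)$ with $s\ge1$. For a finite subgraph $H$, define
\begin{equation}\label{eq:norm}
\|H\|=\frac1s\Biggl(\sum_{z\in Q}\Bigl(\sum_{w\in H}\tau(w,z)\Bigr)^2\Biggr)^{1/2},
\end{equation}
where $w$ runs over the vertices of $H$. Then $\|H\cup H'\|\le\|H\|+\|H'\|$, and $\|H\|$ is at most a constant times the number of vertices of $H$. No constant in this subsection depends on $Q$.

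\begin{lemma}\label{lem:path}
For every integer $j\ge0$ there is $C_j$ such that, for all $a,b\in\Z^d$ and $t\ge0$,
\[
\Pb\bigl(\text{some open path $\gamma$ from $a$ to $b$ has }\|\gamma\|\ge t\bigr)\le C_j(1+t)^{-j}\tau(a,b).
\]
\end{lemma}

\begin{proof}
Consider the probability that some open path from $a$ to $b$ visits $w_1,\dots,w_{2j}$. We sum over the orders of the visits, apply BK, and remove $w_{2j},\dots,w_1$ in turn using~\eqref{eq:3G}. This bounds the probability by
\[
C_j\,\tau(a,b)\prod_{i=1}^{2j}\ \sum_{y\in\{a,b,w_1,\dots,w_{i-1}\}}\tau(y,w_i).
\]
To bound $s^{2j}\E\max_\gamma\|\gamma\|^{2j}$, where an empty maximum is zero, we multiply by $\prod_{i=1}^j\tau(w_{2i-1},z_i)\tau(z_i,w_{2i})$ and sum over all $w_i\in\Z^d$ and $z_i\in Q$. Perform the sums over the triples $(w_{2i-1},w_{2i},z_i)$ in decreasing order of $i$. Each triple produces sums of the following two forms, with $y,y'$ fixed:
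\[
\sum_{z\in Q}\tau^{*2}(z-y)\,\tau^{*2}(z-y'),\qquad\quad \sum_{z\in Q}\sum_w\tau(y,w)\,\tau(w,z)\,\tau^{*2}(z-w).
\]
We have $\sup_y\sum_{z\in Q}\tau(y,z)\le Cs^2$. The first sum is therefore at most $Cs^2$ by Cauchy--Schwarz and $(\tau^{*2})^2\le C\tau$. So is the second, since $\tau\cdot\tau^{*2}$ is summable. Hence $\E\max_\gamma\|\gamma\|^{2j}\le C_j\tau(a,b)$. Markov's inequality settles the case $t\ge1$, and the case $t<1$ is trivial.
\end{proof}

By Lemma~\ref{lem:ladder}(i), Theorem~\ref{thm:reverse} is the case $t=0$ of the next proposition.

\begin{proposition}\label{prop:weighted}
For every integer $j\ge0$ there is $C_j$ such that, for all $v,x,u\in\Z^d$ and $t\ge0$,
\[
\Pb\bigl(\text{some open ladder $\cL$ from $(v,u)$ to $(x,x)$ has }\|\cL\|\ge t\bigr)\le C_j(1+t)^{-j}\tau(v,x)\tau(x,u).
\]
\end{proposition}

\begin{proof}
Call a pair $(v,u)$ \textbf{wide} if $|u-v|>R_0$ and \textbf{narrow} otherwise, and say that it is located \textbf{at} $v$. A \textbf{stretch} is a ladder with at least one cell whose last pair is narrow and whose intermediate pairs are wide.

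\emph{Step 1: stretches.} Apply~\eqref{eq:3G} to $\tau(v,u')\tau(u',a)$ and to $\tau(a,v')\tau(v',u)$. This gives
\begin{equation}\label{eq:contraction}
\sum_{(v',u')\text{ wide}}\frac{\tau(v,u')\tau(u',v')\tau(v',u)\cdot\tau(v',a)\tau(a,u')}{\tau(v,a)\tau(a,u)}
\le C\sup_w\sum_{|y|>R_0}\tau(y)\tau^{*2}(w-y)\le CR_0^{6-d}.
\end{equation}
We fix $R_0$ so that the right-hand side is at most $1/2$. For pairs $P=(v,u)$ and $P'=(v',u')$, let $\Gamma_0(P,P')=\one_{\{P=P'\}}$, $\Gamma_1(P,P')=\tau(v,u')\tau(v',u)$, and
\[
\Gamma_{n+1}(P,P'')=\sum_{P'\text{ wide}}\Gamma_1(P,P')\,\tau(u',v')\,\Gamma_n(P',P'')\qquad(n\ge1).
\]
Thus $\Gamma_n$ is the BK bound for a stretch with $n$ cells, with the last rung omitted. It is symmetric in its two arguments. By~\eqref{eq:contraction} and induction,
\begin{equation}\label{eq:Gamma}
\sum_{P'\text{ narrow, at }a}\Gamma_n(P,P')\le C2^{-n}\tau(v,a)\tau(a,u)\qquad(n\ge0).
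\end{equation}
A stretch with $n$ cells and norm at least $t$ contains a path of norm at least $t/(3n)$. Lemma~\ref{lem:path}, BK and a sum over $n$ therefore give
\begin{equation}\label{eq:stretch}
\Pb\left(\begin{array}{c}\text{some open stretch from $(v,u)$ to a narrow}\\ \text{pair at $a$ has norm at least $t$}\end{array}\right)\le C_j(1+t)^{-j}\tau(v,a)\tau(a,u).
\end{equation}

\emph{Step 2: sprinkling.} Let $q\in[p_c/2,p_c)$ and $\eps=(p_c-q)/(1-q)$. Make every arc \textbf{blue} with probability $q$ and, independently, \textbf{red} with probability $\eps$. Calling an arc open if it has at least one color recovers $\Pb$.

Let $b(a)$ be the probability that a ladder of blue arcs, possibly with no cells, leads from a narrow pair at $0$ to a narrow pair at $a$. By Lemma~\ref{lem:ladder}(ii) and FKG,
\[
b(a)\le\sum_{|u|\le R_0}\Pb_q(0\leadsto a\leadsto u)\le C\,\Pb_q(0\rightleftarrows a),
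\]
so $\|b\|_1\le C\chi_q^{\mathrm{sc}}$ with $C$ independent of $q$.

Let $J(a)$ be the probability that an open stretch containing a red arc leads from a narrow pair at $0$ to a narrow pair at $a$. We claim that $\|J\|_1\le C\eps$, again with $C$ independent of $q$. By BK, an open path from $y$ to $y'$ containing a red arc exists with probability at most $C\eps\,\tau^{*2}(y'-y)$. Suppose that the red arc lies in the cell from $(v,u)$ to $(v',u')$. By translation invariance, we may fix $v=0$ instead of fixing the location of the first pair. By~\eqref{eq:Gamma}, the later cells contribute at most $C\tau^{*2}(v'-u')$ after summation over their number and their pairs. By the symmetry of $\Gamma_n$, the earlier cells, including their last rung, contribute at most $Cg(u)$, where $g=\tau\cdot\tau^{*2}$. Summing over the three paths that may contain the red arc, we get
\[
\|J\|_1\le C\eps\sum_ug(u)\Bigl[2(g*\tau^{*3})(u)+\bigl((\tau^{*2})^2*\tau^{*2}\bigr)(u)\Bigr]
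\le C\eps\Bigl[2\|g\|_1^2\,\|\tau^{*3}\|_\infty+\|g\|_1\|\tau^{*2}\|_3^3\Bigr].
\]
These norms are finite because $d>6$, which proves the claim.

By (P1), $\|b\|_1\|J\|_1\le C\chi_q^{\mathrm{sc}}/\chi_q$. Using Lemma~\ref{lem:little-o}, we now fix $q$ such that
\begin{equation}\label{eq:half}
\|b\|_1\|J\|_1\le\tfrac12 .
\end{equation}
Constants may depend on $q$ from now on. If the ladder in the definition of $b(a)$ or $J(a)$ is also required to have norm at least $t\ge0$, the probability is at most
\begin{equation}\label{eq:part}
C_j(1+t)^{-j}\tau(a)^2 .
\end{equation}
For $J$ this follows from~\eqref{eq:stretch}. For $b$ it follows from the exponential tail in (P1), since the blue outward cluster of $0$ then has at least $c\max\{t,|a|\}$ vertices.

\emph{Step 3: summation.} Ladders without cells need no argument. Cut any other ladder from $(v,u)$ to $(x,x)$ into stretches at its narrow pairs. Keep the first stretch and the $m\ge0$ later stretches that contain a red arc. What remains consists of $m+1$ blue ladders, some possibly empty. These $2m+2$ parts are disjoint, and if the ladder has norm at least $t$, one part has norm at least $t/(2m+2)$.

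For nonnegative functions $f_1,\dots,f_N\le C\tau^2$, singling out a step of length at least $|y|/N$ gives
\[
(f_1*\dots*f_N)(y)\le CN^{2d}\,\tau(y)^2\max_i\prod_{l\ne i}\|f_l\|_1 .
\]
We apply this to the alternating sequence $b,J,b,\dots,J,b$ of length $2m+1$, with at most one entry replaced by $\tau^2$. By~\eqref{eq:half}, the product of norms is at most $C2^{-m}$. The BK inequality, \eqref{eq:stretch} and~\eqref{eq:part} now bound the probability in the proposition by
\[
C_j(1+t)^{-j}\sum_{m\ge0}(2m+2)^{j+2d+1}2^{-m}\sum_a\tau(v,a)\tau(a,u)\tau(a,x)^2 .
\]
Two applications of~\eqref{eq:3G} bound the sum over $a$ by $C\|\tau^{*2}\|_\infty\,\tau(v,x)\tau(x,u)$.
\end{proof}

Combining Theorem~\ref{thm:reverse} with Lemma~\ref{lem:ladder}(iii), we also obtain
\begin{equation}\label{eq:prefix}
\Pb\bigl(\text{there is an open ladder from $(x,x)$ to $(v,u)$}\bigr)\le C\tau(x,v)\tau(v,u)\tau(u,x).
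\end{equation}

\section{Proof of Theorem~\ref{thm:density}}
\label{sec:density}

Two-point diagrams diverge above $p_c$. We therefore prove a critical estimate first, and then transfer it by a change of measure along an exploration. Such changes of measure appear in~\cite{Newman,DM,Hutchcroft}. We use a fourth moment of the likelihood ratio, which avoids a logarithmic loss.

\begin{lemma}\label{lem:both}
We have $\Pb(|\Cin_0|\ge n,\ |\Cout_0|\ge n)\le C/n$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Let $\cG^-$ and $\cG^+$ be independent random sets, each containing every vertex independently with probability $1/n$. By (P2) and Lemma~\ref{lem:law},
\[
M:=\Pb(\cG^-\leadsto0)=\Pb(0\leadsto\cG^+)\le\E\min\{1,|\Cun_0|/n\}\le Cn^{-1/2}.
\]
On $\{\cG^-\leadsto0\leadsto\cG^+\}$, take a ladder as in Lemma~\ref{lem:ladder}(i), and let $(v,u)$ be its second pair. The events $\{\cG^-\leadsto u\}$, $\{u\leadsto v\}$, $\{v\leadsto\cG^+\}$ and $\{v\leadsto0\leadsto u\}$ occur disjointly. By BK and Theorem~\ref{thm:reverse},
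\[
(1-e^{-1})^2\,\Pb(|\Cin_0|\ge n,\ |\Cout_0|\ge n)\le\Pb(\cG^-\leadsto0\leadsto\cG^+)\le CM^2\tau^{*3}(0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $p=p_c+\eps$. By~\cite[Theorem~1.4]{LRS}, $\theta_{\mathrm{sc}}(p)=\Pb_p(|\Cin_0|=|\Cout_0|=\infty)$. The FKG inequality and (P2) give $\theta_{\mathrm{sc}}(p)\ge\theta(p)^2\ge c\eps^2$.

For the upper bound, explore $\Cout_0$ and $\Cin_0$ alternately, one arc at a time, and stop when either exploration is complete. Let $X_1,X_2,\dots$ be the states of the distinct arcs in the order in which they are revealed, and let $T$ be their number. Then $T$ is a stopping time, it is infinite when both clusters are infinite, and $T\le C\min\{|\Cin_0|,|\Cout_0|\}$. By Lemma~\ref{lem:both}, $\Pb(T\ge n)\le C/n$, and so $\E(n\wedge T)^2\le Cn$. The likelihood ratio of $\Pb_p$ with respect to $\Pb$ is the martingale
\[
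Z_n=\prod_{i\le n\wedge T}\Bigl(1+\frac{\eps(X_i-p_c)}{p_c(1-p_c)}\Bigr).
\]
Put $y_n=\E(Z_n-1)^4$. Burkholder's inequality, the bound $Z_i^2\le2+2(Z_i-1)^2$ and Cauchy--Schwarz give
\[
y_n\le C\eps^4\,\E\Bigl[\Bigl(\sum_{i<n\wedge T}Z_i^2\Bigr)^2\Bigr]\le C\eps^4n\Bigl(1+\sum_{i<n}y_i\Bigr).
\]
For $n\le N:=\lceil\eps^{-2}\rceil$ the prefactor is at most $C\eps^2$, so Gronwall's inequality yields $y_N\le C\eps^2$. Since $z\le2+(z-1)^4$ for $z\ge0$, we conclude that
\[
\theta_{\mathrm{sc}}(p)\le\Pb_p(T>N)=\E[Z_N;\,T>N]\le2\,\Pb(T>N)+y_N\le C\eps^2.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:twopoint}}
\label{sec:twopoint}

\subsection{Moments of the volume}

\begin{proposition}\label{prop:moments}
For every integer $k\ge0$, all $x,y\in\Z^d$, and every box $Q$ of radius $s\ge1$,
\begin{equation}\label{eq:condmoment}
\E\bigl[|\Csc_x\cap Q|^k;\ x\rightleftarrows y\bigr]\le C_k\,s^{2k}\tau(x,y)^2 .
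\end{equation}
Consequently, if $k>d/2-1$, then
\begin{equation}\label{eq:moment}
\E|\Csc_0\cap\Lambda_s|^k\le C_k\,s^{2k+2-d}.
\end{equation}
\end{proposition}

\begin{proof}
Order the finite directed subgraphs by the norm~\eqref{eq:norm} associated with $Q$, breaking ties by a fixed enumeration. When $x,y,z_1,\dots,z_k$ are all strongly connected, let $H_k$ be the first open strongly connected subgraph containing them. It exists because critical clusters are finite. Put
\[
a_k(j)=\sum_{z_1,\dots,z_k\in Q}\E\bigl[(1+\|H_k\|)^j;\ y,z_1,\dots,z_k\in\Csc_x\bigr].
\]
A ladder from $(x,x)$ to $(y,y)$ is strongly connected, so $a_0(j)\le C_j\tau(x,y)^2$ by Proposition~\ref{prop:weighted}.

The event $\{H_k=H\}$ is the intersection of $\{H\text{ is open}\}$ with a decreasing event. By FKG, given this event, the arcs outside $H$ are stochastically dominated by $\Pb$. If $z_{k+1}=z$ lies in $\Csc_x$, there are $v,u\in H$ with $v\leadsto z\leadsto u$ without using arcs of $H$. Lemma~\ref{lem:ladder} gives an open ladder $\cL$ from $(v,u)$ to $(z,z)$, disjoint from $H$, such that $H\cup\cL$ is strongly connected. Hence $1+\|H_{k+1}\|\le(1+\|H\|)(1+\|\cL\|)$, and Proposition~\ref{prop:weighted} gives
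\[
\sum_{z_{k+1}\in Q}\E\bigl[(1+\|H_{k+1}\|)^j;\ z_{k+1}\in\Csc_x\bigm|H_k=H\bigr]
\le C_j(1+\|H\|)^j\sum_{z\in Q}\sum_{v,u\in H}\tau(v,z)\tau(z,u).
\]
The last sum equals $s^2\|H\|^2$. Thus $a_{k+1}(j)\le C_js^2a_k(j+2)$, and~\eqref{eq:condmoment} follows by induction.

For~\eqref{eq:moment}, expand the power as a sum over $k$ points and let $y$ be one that is farthest from $0$. By~\eqref{eq:condmoment}, the moment is at most $C_k\sum_{y\in\Lambda_s}\jb y^{2(k-1)}\jb y^{4-2d}\le C_ks^{2k+2-d}$.
\end{proof}

\subsection{The radius}

\begin{proof}[Proof of~\eqref{eq:radius}]
We may assume that $r$ is large. Let $Y=|\Csc_0\cap\Lambda_{2r}\setminus\Lambda_r|$. By FKG, $\E Y\ge cr^{4-d}$, and by~\eqref{eq:condmoment}, $\E Y^2\le Cr^{6-d}$. Hence $\Pb(Y>0)\ge cr^{2-d}$.

If $\Csc_0\not\subseteq\Lambda_r$, there is an open ladder from $(0,0)$ to $(y,y)$ for some $y\in\Lambda_{r+L}\setminus\Lambda_r$. Put $s=r/10$, and call a cell starting from $(v,u)$ \textbf{big} if it leaves $\Lambda_s(v)$. A cell of a ladder is a walk from $v$ to $u$ without repeated arcs. Such a walk, open and leaving $\Lambda_s(v)$, exists with probability at most $Cs^{2-d}$. Indeed, if $u\notin\Lambda_{s/2}(v)$, we bound the probability by $\tau(v,u)$. Otherwise, we cut the walk at its first exit from $\Lambda_s(v)$ and use BK and (P3). By~\eqref{eq:prefix} and BK, ladders with a big cell contribute at most $C\tau^{*3}(0)\,r^{2-d}$.

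If no cell is big, the first pair $(v,u)$ with $v\notin\Lambda_{r/2}$ has both entries in $U=\Lambda_{6s}\setminus\Lambda_{3s}$. By~\eqref{eq:prefix} and Theorem~\ref{thm:reverse}, such ladders contribute at most
\[
C\sum_{y\in\Lambda_{r+L}\setminus\Lambda_r}\ \sum_{v,u\in U}\tau(v)\tau(u)\,\tau(v,y)\tau(y,u)\,\tau(v,u)\le Cr^{d-1}\,r^{8-4d}\,r^{d+2}=Cr^{9-2d}.
\]
This is at most $Cr^{2-d}$ because $d\ge7$.
\end{proof}

\subsection{Necklaces and the two-point function}

Fix an integer $R\ge1$. Let $\xi_x$ be the configuration of the arcs inside $\Lambda_R(x)$, translated to the origin. The following lemma is proved in Appendix~\ref{app:ratio}.

\begin{lemma}\label{lem:ratio}
There are nonnegative functions $f_R^+,f_R^-$ such that, for all values of $\xi_x$ and $\xi_y$,
\[
\Pb(x\leadsto y\mid\xi_x,\xi_y)=\bigl(f_R^+(\xi_x)f_R^-(\xi_y)+o(1)\bigr)\tau(x,y)\qquad\text{as }|x-y|\to\infty .
\]
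\end{lemma}

We set $\kappa_R=\E[f_R^+(\xi_0)f_R^-(\xi_0)]$. For $k\ge2$ and $\eta\in(0,1]$, let $\cX_k=\cX_k(r,\eta)$ be the set of tuples $X=(x_1,\dots,x_k)$ in $\Lambda_{r/\eta}$ whose entries are at mutual distances at least $\eta r$. For a permutation $\pi$ of $\{1,\dots,k\}$ without fixed points, put
\[
\tau_\pi(X)=\prod_{i=1}^k\tau(x_i,x_{\pi(i)})\asymp r^{k(2-d)}.
\]
Here and below, constants may depend on $k$ and $\eta$. We need two events.
\begin{itemize}
\item $F^R_\pi(X)$ is the event that, for every $i$, we have $x_i\leadsto x_{\pi(i)}$ off $\bigcup_{l\ne i,\pi(i)}\Lambda_R(x_l)$.
\item When $\pi$ is a single $k$-cycle, $N_\pi^R(X)$ is the event that there are vertices $a_i,b_i$ with $a_i\leadsto x_i\leadsto b_i$ inside $\Lambda_R(x_i)$, and disjoint open paths $\gamma_i$ from $b_i$ to $a_{\pi(i)}$. We call this structure an \textbf{$R$-necklace} through $X$, and the $\gamma_i$ its \textbf{strands}. Only the strands are required to be disjoint.
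\end{itemize}

\begin{lemma}\label{lem:sandwich}
For fixed $R$, uniformly in $X\in\cX_k$ as $r\to\infty$,
\[
\Pb(F_\pi^R(X))\ge(\kappa_R^k+o(1))\,\tau_\pi(X),\qquad\Pb(N_\pi^R(X))\le(\kappa_R^k+o(1))\,\tau_\pi(X).
\]
\end{lemma}

\begin{proof}
Let $\cF$ be generated by $\xi_{x_1},\dots,\xi_{x_k}$. An open path from $x_i$ to $x_j$ that meets a third box exists with probability $O(r^{4-2d})$, and conditioning on $\cF$ multiplies probabilities by at most $C_R$. By Lemma~\ref{lem:ratio}, the conditional probability of $x_i\leadsto x_j$ given $\cF$ is therefore $(f_R^+(\xi_{x_i})f_R^-(\xi_{x_j})+o(1))\tau(x_i,x_j)$, whether or not the path is required to avoid the other boxes.

Given $\cF$, the event $F_\pi^R$ is an intersection of $k$ such increasing events, and we apply FKG. On $N^R_\pi$, the events $\{x_i\leadsto x_{\pi(i)}\}$ occur disjointly as events of the arcs not fixed by $\cF$, and we apply BK. In both cases the product of the conditional probabilities has expectation $(\kappa_R^k+o(1))\tau_\pi(X)$, because the $\xi_{x_i}$ are independent.
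\end{proof}

Let $W^R(x,y)$ be the event that some open ladder from $(x,x)$ to $(y,y)$ contains no $R$-necklace through $(x,y)$.

\begin{lemma}\label{lem:W}
We have $\lim_{R\to\infty}\limsup_{|x-y|\to\infty}\Pb(W^R(x,y))/\tau(x,y)^2=0$.
\end{lemma}

\begin{proof}
Let $K<R$. By~\eqref{eq:prefix}, Theorem~\ref{thm:reverse} and~\eqref{eq:3G}, ladders having a pair $(v,u)$ outside $\Lambda_K(x)^2\cup\Lambda_K(y)^2$ contribute at most
\[
C\sum_{(v,u)\notin\Lambda_K(x)^2\cup\Lambda_K(y)^2}\tau(x,v)\tau(v,y)\,\tau(v,u)\,\tau(x,u)\tau(u,y)\le C\tau(x,y)^2\bigl[T_K+\tau^{*3}(x-y)\bigr].
\]
Any other ladder has a cell from some $(v,u)\in\Lambda_K(x)^2$ to some $(v',u')\in\Lambda_K(y)^2$. The earlier cells form a strongly connected graph containing $x,v,u$. The rung and the later cells form a strongly connected graph containing $y,v',u'$. Either graph may be a single vertex. If they lie in $\Lambda_R(x)$ and $\Lambda_R(y)$, respectively, then the paths from $v$ to $u'$ and from $v'$ to $u$ are the strands of an $R$-necklace. By BK, the remaining case contributes at most $CK^{4d}\vartheta(R-K)\tau(x,y)^2$ for large $|x-y|$. Let $|x-y|$, then $R$, then $K$ tend to infinity.
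\end{proof}

\begin{proof}[Proof of~\eqref{eq:twopoint}]
Let $\pi$ be the transposition of two elements. Then
\[
F_\pi^R(0,x)=\{0\rightleftarrows x\}\subseteq N_\pi^R(0,x)\cup W^R(0,x).
\]
By Lemmas~\ref{lem:sandwich} and~\ref{lem:W}, there are $\delta_R\to0$ with
\[
\kappa_R^2\le\liminf_{|x|\to\infty}\frac{\Pb(0\rightleftarrows x)}{\tau(x)^2}\le\limsup_{|x|\to\infty}\frac{\Pb(0\rightleftarrows x)}{\tau(x)^2}\le\kappa_R^2+\delta_R .
\]
Hence the ratio has a finite limit $\kappa^2$, and $\kappa_R\to\kappa$. The FKG inequality gives $\kappa\ge1$.
\end{proof}

\section{Proof of Theorems~\ref{thm:soup} and~\ref{thm:volume}}
\label{sec:soup}

We first compute the $k$-point functions in an averaged sense, and then apply the method of moments.

\subsection{Most tuples lie on one necklace}

Let $\SC(X)$ be the event that the entries of $X$ are all strongly connected. By~\eqref{eq:condmoment},
\begin{equation}\label{eq:kbound}
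\sum_{X\in\cX_k}\Pb(\SC(X))\le Cr^{2k}.
\end{equation}
Call a family of events $B^R(X)$ \textbf{negligible} if, for every $\eta$,
\[
\lim_{R\to\infty}\limsup_{r\to\infty}\ r^{-2k}\sum_{X\in\cX_k}\Pb(B^R(X))=0 .
\]
For instance, $W^R(x_1,x_2)$ is negligible by Lemma~\ref{lem:W}.

\begin{lemma}\label{lem:extend}
Let $2\le l\le k$. If $B^R(x_1,\dots,x_l)\subseteq\SC(x_1,\dots,x_l)$ is negligible, then so is the family $B^R(x_1,\dots,x_l)\cap\SC(x_1,\dots,x_k)$.
\end{lemma}

\begin{proof}
Let $Y=|\Csc_{x_1}\cap\Lambda_{r/\eta}|$. By Cauchy--Schwarz, the sum to be estimated is at most
\[
\sum_{\cX_l}\E[Y^{k-l};B^R]\le\Bigl(\sum_{\cX_l}\Pb(B^R)\Bigr)^{1/2}\Bigl(\sum_{\cX_2}\E[Y^{2k-l-2};\,x_1\rightleftarrows x_2]\Bigr)^{1/2}.
\]
The last factor is at most $Cr^{2k-l}$ by~\eqref{eq:condmoment}.
\end{proof}

We now add one point to a necklace. An \textbf{ear} through $z$ consists of two strands $\gamma_i,\gamma_{i'}$, vertices $v\in\gamma_i$ and $u\in\gamma_{i'}$, and open paths from $v$ to $z$ and from $z$ to $u$ that are disjoint from all strands. These two paths may overlap each other. Every $z$ that is strongly connected to the necklace has an ear. The ear is \textbf{$R'$-local} if $i=i'$ and if its two paths and the segment of $\gamma_i$ between $v$ and $u$ all lie in $\Lambda_{R'}(z)$.

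For $R'\ge R$, an $R$-necklace with an $R'$-local ear yields an $R'$-necklace that also passes through $z$. Indeed, if $v$ precedes $u$ on $\gamma_i$, we remove the segment between them. Otherwise, we cut $\gamma_i$ at $v$ and use that $v\leadsto z\leadsto u\leadsto v$ inside $\Lambda_{R'}(z)$.

For $k\ge3$, let $E^{R,R'}(X)$ be the event that some $R$-necklace through $(x_1,\dots,x_{k-1})$ has an ear through $x_k$ that is not $R'$-local.

\begin{lemma}\label{lem:ear}
For fixed $R$, we have $\lim_{R'\to\infty}\limsup_{r\to\infty}\sup_{X\in\cX_k}r^{k(d-2)}\,\Pb(E^{R,R'}(X))=0$.
\end{lemma}

\begin{proof}
Write $z=x_k$. At the cost of a factor $C_R$, fix the cyclic order, the endpoints of the strands, and the indices $i,i'$. We use BK and Theorem~\ref{thm:reverse}. If $i\ne i'$, each of these two strands, say from $b$ to $a$, contributes at most
\[
\sum_w\tau(b,w)\tau(w,a)\tau(w,z)\le Cr^{2-d}r^{4-d}
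\]
by~\eqref{eq:3G}. This case therefore has probability at most $Cr^{k(2-d)}r^{6-d}$.

Suppose that $i=i'$. Let $\gamma_i$ run from $b$ to $a$, and let $w,w'$ be the vertices $v,u$ in their order along $\gamma_i$. Let $h(w,w')$ be the probability that there are a segment from $w$ to $w'$ and, disjointly from it, the two paths of an ear, not all contained in $\Lambda_{R'}(z)$. We always have $h(w,w')\le C\tau(w,w')\tau(w,z)\tau(z,w')$. All vertices of these three paths are reachable from $w$, so also $h(w,w')\le\vartheta(R'-K)$ when $w\in\Lambda_K(z)$. Use the second bound on $\Lambda_K(z)^2$, and the first bound together with~\eqref{eq:3G} elsewhere. For large $r$, this gives
\[
\sum_{w,w'}\tau(b,w)\,h(w,w')\,\tau(w',a)\le Cr^{4-2d}\bigl[K^{2d}\vartheta(R'-K)+T_K+r^{6-d}\bigr],
\]
where $r^{6-d}$ accounts for $\tau^{*3}(b-z)$, $\tau^{*3}(a-z)$ and $\tau^{*3}(a-b)$. The other strands contribute $Cr^{(k-2)(2-d)}$. Let $r$, then $R'$, then $K$ tend to infinity.
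\end{proof}

Call a triple $(x,y,z)$ \textbf{$R$-bad} if $\SC(x,y,z)$ occurs and $x\rightleftarrows y$ off $\Lambda_R(z)$.

\begin{lemma}\label{lem:generic}
The following families are negligible:
\begin{enumerate}
\item[$(i)$] for each $k\ge2$, the event that $\SC(X)$ occurs but there is no $R$-necklace through $X$;
\item[$(ii)$] the event that $(x_1,x_2,x_3)$ is $R$-bad.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=2$, the event in (i) is contained in $W^R$. For $k\ge3$ and $R'\ge R$, suppose that $\SC(X)$ occurs without an $R'$-necklace. Then either there is no $R$-necklace through $(x_1,\dots,x_{k-1})$, or $E^{R,R'}(X)$ occurs. Letting $r$, then $R'$, then $R$ tend to infinity, we obtain (i) by induction from Lemmas~\ref{lem:extend} and~\ref{lem:ear}.

If $(x_1,x_2,x_3)$ is $R'$-bad, some open ladder from $(x_1,x_1)$ to $(x_2,x_2)$ avoids $\Lambda_{R'}(x_3)$. Either $W^R(x_1,x_2)$ occurs, or this ladder contains an $R$-necklace. No ear of that necklace through $x_3$ can be $R'$-local, so in the second case $E^{R,R'}$ occurs. The same limits give (ii).
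\end{proof}

Let $\cP$ be a partition of $\{1,\dots,k\}$ into blocks of size at least two. Let $\sigma_\cP(X)$ be the probability that $x_i\rightleftarrows x_j$ exactly when $i$ and $j$ lie in the same block. Write $\pi\vdash\cP$ when the orbits of the permutation $\pi$ are the blocks of $\cP$.

\begin{proposition}\label{prop:kpoint}
For every such $\cP$ and every $\eta$,
\[
\lim_{r\to\infty}r^{-2k}\sum_{X\in\cX_k}\Bigl|\sigma_\cP(X)-\kappa^k\sum_{\pi\vdash\cP}\tau_\pi(X)\Bigr|=0 .
\]
\end{proposition}

\begin{proof}
For a block $B$, write $X_B=(x_i)_{i\in B}$. Distinct clusters use disjoint sets of arcs, so BK gives
\begin{equation}\label{eq:BKblocks}
\sigma_\cP(X)\le\prod_{B\in\cP}\Pb(\SC(X_B)).
\end{equation}
We bound each factor using Lemmas~\ref{lem:sandwich} and~\ref{lem:generic}(i). Since $\kappa_R\to\kappa$, this and~\eqref{eq:kbound} show that the positive part of the difference in the proposition has sum $o(r^{2k})$.

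For the negative part, let $\mathrm{Bad}$ be the event that some three distinct entries of $X$ form an $R$-bad triple. For every $\pi$ without fixed points, $F_\pi^R\cap\mathrm{Bad}$ is negligible. Indeed, on this event the strong connectivity classes of $X$ have size at least two, and one of them contains a bad triple. Being bad is an increasing event that is realized inside the cluster of the triple. We can therefore factorize over the classes by BK, and use Lemmas~\ref{lem:generic}(ii) and~\ref{lem:extend} for that class and~\eqref{eq:kbound} for the others.

On $F_\pi^R\setminus\mathrm{Bad}$, the classes are exactly the orbits of $\pi$. Each orbit is strongly connected, and if $x_j\rightleftarrows x_i$ with $j$ outside the orbit of $i$, then $(x_i,x_{\pi(i)},x_j)$ is bad.

Furthermore, the events $F^R_\pi\setminus\mathrm{Bad}$ with $\pi\vdash\cP$ are disjoint. Suppose that $F_\pi^R$ and $F_{\pi'}^R$ both occur and $\pi'(i)\ne\pi(i)$. Step from $i$ to $\pi'(i)$ and then follow $\pi$ back to $i$. This route omits $\pi(i)$, so $(x_i,x_{\pi'(i)},x_{\pi(i)})$ is bad.

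It follows that
\[
\sigma_\cP(X)\ge\sum_{\pi\vdash\cP}\bigl[\Pb(F_\pi^R)-\Pb(F_\pi^R\cap\mathrm{Bad})\bigr].
\]
We conclude by Lemma~\ref{lem:sandwich}, letting $r$ and then $R$ tend to infinity.
\end{proof}

\subsection{Convergence to the loop soup}

Let $C_c^+$ denote the nonnegative continuous functions on $\R^d$ with compact support. For $k\ge2$ and $f_1,\dots,f_k\in C_c^+$, the Markov property in~\eqref{eq:loop} gives the standard formula (see~\cite{LeJan})
\begin{equation}\label{eq:loopmoments}
\int\prod_{i=1}^k\mu(f_i)\,\Loop(d\mu)=\sum_{\pi\text{ a $k$-cycle}}\int\prod_{i=1}^kf_i(x_i)\,\mathsf G(x_i-x_{\pi(i)})\,dx_1\cdots dx_k .
\end{equation}

\begin{lemma}\label{lem:momentconv}
Let $\cP=\{B_1,\dots,B_m\}$ be a partition of $\{1,\dots,k\}$ into blocks of size at least $d$, and let $f_1,\dots,f_k\in C_c^+$. Then
\[
\lim_{r\to\infty}\E\sum_{S_1,\dots,S_m\text{ distinct}}\ \prod_{a=1}^m\prod_{i\in B_a}\mu^r_{S_a}(f_i)=\prod_{a=1}^m\int\prod_{i\in B_a}\mu(f_i)\,\Loop(d\mu)<\infty .
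\]
\end{lemma}

\begin{proof}
The expectation equals $r^{-2k}\sum_X\sigma_\cP(X)\prod_if_i(x_i/r)$. Choose $M\ge1$ so that $[-M,M]^d$ contains all the supports, and let $\eta<1/M$. By Proposition~\ref{prop:kpoint} and~\eqref{eq:H}, the sum over $\cX_k(r,\eta)$ converges to the product of the integrals~\eqref{eq:loopmoments}, restricted to points at mutual distances at least $\eta$. By monotone convergence, it remains to show that tuples with $|x_i-x_j|<\eta r$ for some $i\ne j$ contribute $o(1)$ as $\eta\to0$, uniformly in $r\ge1/\eta$.

We factorize by~\eqref{eq:BKblocks}. In the rest of this proof, constants do not depend on $\eta$. For a block $B$ of size $l$ with one point fixed, \eqref{eq:moment} shows that the sum of $r^{-2l}\,\Pb(\SC(X_B))$ over its other points in $\Lambda_{Mr}$ is at most $Cr^{-d}$. So an unconstrained block contributes at most $C$, and a close pair in different blocks contributes at most $C\eta^d$. A block of size $l$ that contains a close pair contributes at most
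\[
Cr^{d-2l}\,\E\bigl[|\Csc_0\cap\Lambda_{\eta r}|\,|\Csc_0\cap\Lambda_{2Mr}|^{l-2}\bigr]\le C\eta^{(2l-d)/(l-1)},
\]
by H\"older's inequality and~\eqref{eq:moment} with exponent $l-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:soup}]
Fix a nonzero $\phi\in C_c^+$. Define finite measures on $\cM^m$ and $\cM$ by
\[
\alpha_r^{(m)}=\E\sum_{S_1,\dots,S_m\text{ distinct}}\Bigl(\prod_{a=1}^m\mu_{S_a}^r(\phi)^d\Bigr)\,\delta_{(\mu^r_{S_1},\dots,\mu^r_{S_m})},\qquad\alpha(d\mu)=\mu(\phi)^d\,\Loop(d\mu).
\]
We claim that $\alpha_r^{(m)}\to\alpha^{\otimes m}$ weakly. By Lemma~\ref{lem:momentconv}, the total masses converge, as do all joint moments of the variables $\mu_a(f)$ with $f\in C_c^+$.

The continuum analogue of~\eqref{eq:3G} gives $\int f(x)\mathsf G(y-x)\mathsf G(x-y')\,dx\le C_f\mathsf G(y-y')$. Integrating out one point at a time in~\eqref{eq:loopmoments}, we get $\int\mu(f)^k\,\Loop(d\mu)\le k!\,C_f^k$ for $k\ge d$. Applied to $f+\phi$, this shows that $\mu(f)$ has an exponential moment under $\alpha$. The method of moments now proves the claim with the vague topology in place of the weak topology.

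To pass to the weak topology, it suffices to check that no mass escapes to infinity (see~\cite[Chapter~4]{Kallenberg} for both criteria). By BK and~\eqref{eq:condmoment}, for large $M$ and $r$,
\begin{equation}\label{eq:escape}
\int\mu_1\bigl(\R^d\setminus[-M,M]^d\bigr)\,d\alpha_r^{(m)}\le Cr^{-4}\sum_{x:\,\phi(x/r)>0}\ \sum_{y\notin\Lambda_{Mr}}\tau(x,y)^2\le CM^{4-d}.
\end{equation}
This proves the claim.

Let $F$ be a test function with compact set $K$, and take $\phi\ge\one_K$. For each $n\ge1$, the function $F(\mu)^n/\mu(\phi)^d$, set to zero when $\mu(\phi)=0$, is bounded and continuous. Hence, for all $n_1,\dots,n_m\ge1$,
\[
\E\sum_{S_1,\dots,S_m\text{ distinct}}\ \prod_{a=1}^mF(\mu^r_{S_a})^{n_a}\longrightarrow\prod_{a=1}^m\int F^{n_a}\,d\Loop .
\]
Thus every moment of $\sum_SF(\mu_S^r)$ converges to the corresponding moment of $\sum_{\mu\in\Pi}F(\mu)$. The latter is a compound Poisson variable with bounded jumps, so its law is determined by its moments.
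\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Take $\psi\in C_c^+$ with $\int\psi=1$, and let $F(\mu)=\mu(\psi)\one_{\{\mu(\R^d)\ge1\}}$. By translation invariance and~\eqref{eq:loop},
\[
\E\sum_SF(\mu_S^r)\sim r^{d-2}\,\Pb(|\Csc_0|\ge r^2),\qquad\int F\,d\Loop=\int_1^\infty(4\pi Dt)^{-d/2}\,dt=\frac{2(4\pi D)^{-d/2}}{d-2}.
\]
It suffices to prove that the first quantity converges to the second, and then to take $r=\sqrt n$.

Let $M$ be large, and let $\phi\in C_c^+$ equal $1$ on $[-M,M]^d$. Let $h:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,\infty)$. Put $F_M(\mu)=F(\mu)h(\mu(\phi))$. The function $F_M(\mu)/\mu(\phi)^d$ is bounded, and it is $\alpha$-almost everywhere continuous because $\Loop(\mu(\R^d)=1)=0$. The convergence $\alpha_r^{(1)}\to\alpha$ therefore gives $\E\sum_SF_M(\mu_S^r)\to\int F_M\,d\Loop$. Moreover,
\[
0\le F(\mu)-F_M(\mu)\le2\,\mu(\psi)\,\mu\bigl(\R^d\setminus[-M,M]^d\bigr).
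\]
As in~\eqref{eq:escape}, the right-hand side contributes $O(M^{4-d})$ on the lattice, uniformly in large $r$. By~\eqref{eq:loopmoments} with $k=2$, the same bound holds under $\Loop$. Letting $M\to\infty$ finishes the proof.
\end{proof}

\appendix

\section{The conditioned two-point function}
\label{app:ratio}

Lemma~\ref{lem:ratio} is a directed form of the asymptotic independence of the two ends of a long connection. For undirected statements of this kind, see~\cite{ASS} and~\cite[Theorem~1.11]{BRH}. We derive it from (P4).

\begin{proof}[Proof of Lemma~\ref{lem:ratio}]
We may take $x=0$. Write $Q=\Lambda_R$ and $Q'=\Lambda_R(y)$, and fix values $\xi,\xi'$ of $\xi_0,\xi_y$.

\emph{One end.} We first find $f_R^+(\xi)$ such that, for fixed $m$ and uniformly in $V,W\subseteq\Lambda_m(y)$,
\begin{equation}\label{eq:oneend}
\Pb(0\leadsto V\text{ off }W\mid\xi)=f_R^+(\xi)\,\Pb(0\leadsto V\text{ off }W)+o(\tau(y))\qquad\text{as }|y|\to\infty .
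\end{equation}
Let $\zeta$ be critical undirected percolation, and let $O$ be the event that all edges inside $Q$ are open in $\zeta$. Form a directed graph $\zeta^\xi$ by using $\xi$ inside $Q$ and both orientations of every other open edge of $\zeta$. Let $U$ be the event that $0\leadsto V$ off $W$ in $\zeta^\xi$, and let $E_n$ be the cylinder event that $0\leadsto\Lambda_n^c$ in $\zeta^\xi$. The exploration behind Lemma~\ref{lem:law} shows that the left-hand side of~\eqref{eq:oneend} equals $\Pb(U)=\Pb(O\cap U)/\Pb(O)$.

For fixed $n>R$ and large $|y|$,
\[
O\cap U\subseteq O\cap E_n\cap\{0\leftrightarrow V\text{ off }W\}.
\]
On the difference of these events, take a path realizing $E_n$, stopped when it leaves $\Lambda_n$, and an undirected path from $0$ to $V$ off $W$. Their portions after their last visits to $Q$ share no vertex, since otherwise $U$ would occur. By BK, the difference has probability at most $C_{R,m}\vartheta(n-R)\tau(y)$. Applying (P4) to $O\cap E_n$ and then letting $n\to\infty$ proves~\eqref{eq:oneend}, with the decreasing limit
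\[
f_R^+(\xi)=\lim_{n\to\infty}\frac{\nu(O\cap E_n)}{\Pb(O)} .
\]

\emph{Both ends.} Let $m>R+L$, and let $\mathcal K$ be the set of vertices reachable from $0$ off $Q'$. Any function of $\mathcal K\cap\Lambda_m(y)$ that vanishes on the empty set is a linear combination of the indicators $\one_{\{\mathcal K\cap V\ne\varnothing\}}$ with $V\subseteq\Lambda_m(y)$. For such a function $h$ with values in $[0,1]$, \eqref{eq:oneend} with $W=Q'$ gives
\begin{equation}\label{eq:trace}
\E[h\mid\xi]=f_R^+(\xi)\,\E h+o(\tau(y)).
\end{equation}
The set $\mathcal K$ is determined by the arcs from $\mathcal K$ to $\Z^d\setminus Q'$, and is independent of $\xi_y$. We have $0\leadsto y$ exactly when some open path to $y$ starts with an arc from $\mathcal K$ into $Q'$ and does not return to $\mathcal K$. Such a path uses none of the arcs that determine $\mathcal K$.

Let $h$ be the conditional probability, given $\mathcal K$ and $\xi'$, that such a path exists inside $\Lambda_m(y)$. It depends on $\mathcal K$ only through $\mathcal K\cap\Lambda_m(y)$, vanishes when this set is empty, and is unaffected by conditioning on $\xi$. Paths that leave $\Lambda_m(y)$ contribute at most $C_R\tau(y)\vartheta(m-R)$, with or without conditioning on $\xi$. This is because $\mathcal K$ must contain a neighbor of $Q'$, and unrevealed arcs must lead from $Q'$ to $\Lambda_m(y)^c$. Applying~\eqref{eq:trace} and then letting $m\to\infty$, we obtain
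\[
\Pb(0\leadsto y\mid\xi,\xi')=f_R^+(\xi)\,\Pb(0\leadsto y\mid\xi')+o(\tau(y)).
\]
Finally, reverse all arcs and apply~\eqref{eq:oneend} with $V$ a single vertex and $W=\varnothing$. This gives $\Pb(0\leadsto y\mid\xi')=(f_R^-(\xi')+o(1))\tau(y)$, where $f_R^-(\xi')$ is $f_R^+$ evaluated at the reversal of $\xi'$.
\end{proof}

\end{document}
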